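# The anisotropic De Giorgi conjecture with limits ±1 fails in ℝ⁵, for an open set of anisotropies

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper a *norm* on $\mathbb R^N$ is an even, one-homogeneous function $F$, smooth and positive away from $0$, such that $H=F^2/2$ has positive definite Hessian away from $0$. Norms carry the $C^\infty(\mathbb S^{N-1})$ topology. A *double well* is a smooth function $W$ with $W(\pm1)=0$, $W''(\pm1)>0$, and $W>0$ elsewhere. With $a=DH$, we study

$$\mathcal N(u):=-\varepsilon^2\operatorname{div}a(Du)+W'(u)=0. \tag{1.1}$$

The energy density is $e(u)=\varepsilon H(Du)+W(u)/\varepsilon$. A *global minimizer* minimizes the energy under all compactly supported perturbations. Let $q:\mathbb R\to(-1,1)$ solve $q'=\sqrt{2W(q)}$, translated so that $\int tq'(t)^2dt=0$. If $W$ is even, then $q(0)=0$.

De Giorgi's conjecture *with limits* asserts that a solution satisfying

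$$\partial_Nu>0,\qquad \lim_{x_N\to\pm\infty}u(x',x_N)=\pm1\quad\text{for every }x' \tag{1.2}$$

is one-dimensional.

### Known results

For the Euclidean norm and $W=(1-u^2)^2/4$, this is true for $N\le8$ (Savin [Sa]) and false for $N\ge9$ (del Pino–Kowalczyk–Wei [dPKW]). For general norms, the best results known to me are the following.

- Mooney and Yang [MY] constructed nonlinear entire anisotropic minimal graphs in $\mathbb R^5$, for certain $O(2)\times O(2)$-invariant norms.
- For these norms and the quartic $W$, Lu, Wang, Wei and Wu [LWWW] constructed solutions that are not one-dimensional: stable solutions and a global minimizer in $\mathbb R^4$, and a monotone solution in $\mathbb R^5$. They do not obtain the limits in (1.2). They also point out that their construction does not show that the nodal set is close to the Mooney–Yang graph.
- Chen, Lan and Liu [CLL] then proved that in $\mathbb R^4$, for every norm, (1.2) implies one-dimensionality.

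These results leave open whether the theorem of [CLL] is sharp. We prove that it is. We also show that its failure in $\mathbb R^5$ does not depend on any rotational symmetry of $F$ or on the form of $W$.

### New results

Write $X=(x,z)\in\mathbb R^4\times\mathbb R$ and $r=|x|$. A norm on $\mathbb R^4$ is *admissible* if, roughly, it has a strictly stable, strictly minimizing regular cone (Definition 2.1). Such a cone comes with an exponent $\mu\in(0,1)$ and a foliation by minimal hypersurfaces $\Gamma_t=\{w=t\}$, where $w$ is homogeneous of degree $1+\mu$.

**Theorem 1.** *Let $F$ be any norm on $\mathbb R^5$ whose restriction to $\mathbb R^4\times\{0\}$ is admissible, and let $W$ be any double well. For every $\varepsilon\in(0,1]$, equation (1.1) has a smooth globally minimizing solution $u_\varepsilon:\mathbb R^5\to(-1,1)$ with the following properties.*

*(a) It satisfies (1.2) and is not one-dimensional.*

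*(b) The level set $\{u_\varepsilon=q(0)\}$ is an entire graph $z=\varphi_\varepsilon(x)$. There is a smooth entire $F$-minimal graph $z=\varphi_0(x)$, with $\varphi_0=w+o(r^{1+\mu})$, such that*

$$|\varphi_\varepsilon-\varphi_0|\le Cr^{-\theta}\ \text{ for }r\ge C,\qquad \lim_{\varepsilon\to0}\ \sup_{\mathbb R^4}|\varphi_\varepsilon-\varphi_0|=0 .$$

*Here $C,\theta>0$ do not depend on $\varepsilon$.*

**Theorem 2.** *Take any admissible norm on $\mathbb R^4$, any double well, and $\varepsilon\in(0,1]$. For every $t\in\mathbb R$, including the cone $t=0$, there is a global minimizer in $\mathbb R^4$ with $u=q(d/\varepsilon)+O(r^{-\gamma})$. Here $d$ is the anisotropic signed distance to $\Gamma_t$, and $\gamma>\mu$. These minimizers are pairwise distinct and are not one-dimensional.*

**Theorem 3.** *Define a norm on $\mathbb R^N$ by*

$$F_N(p)^{10}=(p_1^2+p_2^2)^5+(p_3^2+p_4^2)^5+10^{-3}|p|^{10}.$$

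*Then $F_4$ and all norms in a neighbourhood of it are admissible.*

Adding dummy variables gives the following.

**Corollary.** *For every $N\ge5$, every norm in a neighbourhood of $F_N$, and every double well, De Giorgi's conjecture with limits is false. The anisotropic Bernstein theorem also fails for all these norms.*

The properties of the Mooney–Yang leaf recorded in [LWWW, §3] show that the norm used there is admissible. So Theorem 1 also applies to their equation. We do not address the conjecture in $\mathbb R^4$ without limits.

### Method

Section 3 constructs an almost minimal graph whose slice at height $z$ follows $\Gamma_z$. This picture comes from Simon [Si] and [MY], and the gluing with two weights follows Székelyhidi [Sz]. We use the spectral theory of a compact dilation operator in place of symmetry.

Section 4 builds barriers outside a compact set. It uses the anisotropic distance, as in [LWWW], and a second-order correction, as in [dPKW]. Section 5 uses a calibration to keep minimizers between the barriers. Section 6 obtains monotonicity by sliding, as in [BHM]. Section 7 proves Theorem 3.

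## 2. Preliminaries

### The equation

We have $a(p)-a(p')=A(p-p')$, where the matrix $A=\int_0^1D^2H(p'+s(p-p'))\,ds$ is bounded and uniformly positive. So the difference of two bounded solutions solves a linear uniformly elliptic equation in divergence form with bounded coefficients. The same holds, with an inequality, for sub- and supersolutions.

The strong maximum principle and Harnack's inequality therefore apply to such differences. Applying this to difference quotients shows that bounded solutions satisfy interior $C^{1,\alpha}$ estimates. They are smooth where $Du\neq0$.

### Hypersurfaces

For a hypersurface $S$ with unit normal $\nu$, put $\mathcal M(S)=-\operatorname{div}_SDF(\nu)$. We call $S$ *$F$-minimal* if $\mathcal M(S)=0$. The normal graph $S_v$ of a function $v$ satisfies

$$\mathcal M(S_v)=\mathcal M(S)+Jv+Q(v),\qquad Jv=\operatorname{div}_S(\Psi\nabla v)+\operatorname{tr}(\Psi A_S^2)v,$$

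where $\Psi=D^2F(\nu)|_{TS}>0$ and $A_S$ is the second fundamental form.

We write $f=O_*(m)$ if $|\nabla^kf|\le C_k\,m\,r^{-k}$ for all $k\ge0$ and large $r$. Suppose $A_S=O_*(1/r)$, $v=O_*(m_1r)$ and $v'=O_*(m_2r)$, with $m_1,m_2$ small. Taylor's formula at scale $r$ gives

$$Q(v+v')-Q(v)=O_*\big((m_1+m_2)m_2/r\big). \tag{2.1}$$

We repeatedly use the following standard fact.

**(L)** If $B>0$ and $JB<0$ on a region, then the maximum principle holds on its relatively compact subdomains. If $f$ is locally Hölder and $|f|\le-JB$, then $Jv=f$ has a solution with $|v|\le B$.

The solution is a limit of Dirichlet solutions on an exhaustion. Schauder estimates on balls of radius $cr$ give the corresponding derivative bounds.

Throughout, $\chi$ is a smooth nondecreasing function with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

### Admissible norms

**Definition 2.1.** A norm $G$ on $\mathbb R^4$ is *admissible* if there exist a cone $\mathcal C\subset\mathbb R^4\setminus\{0\}$ over a smooth closed connected surface in $\mathbb S^3$, and smooth properly embedded hypersurfaces $\Gamma_\pm\subset\mathbb R^4$ lying in the two complementary open cones $\Omega_\pm$, such that:

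- **(A1)** $\mathcal C$ and $\Gamma_\pm$ are $G$-minimal. Each ray from $0$ in $\Omega_\pm$ meets $\Gamma_\pm$ exactly once, and transversally.
- **(A2)** The equation $J_{\mathcal C}v=0$ has positive solutions $\psi,\psi^*$, homogeneous of degrees $-\mu,-\mu^*$, with $0<\mu<\mu^*<1$.
- **(A3)** Outside a compact set, $\Gamma_\pm$ is the normal graph over $\mathcal C$ of $\mp\psi+O_*(r^{-\mu-\delta_0})$ for some $\delta_0>0$. Here the normal of $\mathcal C$ points into $\Omega_-$.

Put $\Gamma_0=\mathcal C$ and $\Gamma_t=|t|^{1/(1+\mu)}\Gamma_{\operatorname{sgn}t}$. The end of $\Gamma_t$ is the graph of $-t\psi+O_*(r^{-\mu-\delta_0})$.

Define $w=t$ on $\Gamma_t$ and $w(0)=0$. Then $w$ is continuous and homogeneous of degree $1+\mu$. Orient $\Gamma_t$ towards $\{w<t\}$. The resulting unit normal field $\nu(x)$ is continuous on $\mathbb R^4\setminus\{0\}$ and smooth off $\mathcal C$.

**Lemma 2.2.** *For each $\gamma\in(0,\mu^*)\setminus\{\mu\}$ there is a positive $Z_\gamma\in C^\infty(\mathbb R^4\setminus\{0\})$, homogeneous of degree $-\gamma$, such that on every leaf $\Gamma_t$*

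$$\operatorname{sgn}(\mu-\gamma)\,JZ_\gamma\ge c\,r^{-2-\gamma}. \tag{2.2}$$

*Proof.* If $\zeta>0$ and $J\zeta=0$, then $J(\zeta h)=\zeta\mathcal Lh$, where $\mathcal Lh=\zeta^{-2}\operatorname{div}(\zeta^2\Psi\nabla h)$. Moreover,

$$\mathcal Lf(h)=f'(h)\mathcal Lh+f''(h)\Psi\nabla h\cdot\nabla h .$$

On $\mathcal C$ take $Z=\psi(\psi^*/\psi)^\vartheta$ with $\vartheta=(\gamma-\mu)/(\mu^*-\mu)$. It satisfies (2.2), because $\nabla(\psi^*/\psi)\ne0$ and $\vartheta(\vartheta-1)$ has the sign of $\mu-\gamma$. Extend $Z$ smoothly and homogeneously to a conical neighbourhood of $\mathcal C$. By (A3), inequality (2.2) persists on the ends of $\Gamma_\pm$.

On $\Gamma_\pm$, dilations give the positive Jacobi field $\zeta=|x\cdot\nu|\asymp r^{-\mu}$. On the end put $h=Z/\zeta$. It tends to $0$ if $\gamma>\mu$ and to $\infty$ if $\gamma<\mu$.

Choose a nondecreasing $f$, concave in the first case and convex in the second, such that $f(h)=h$ near infinity and $f(h)$ is a positive constant near the inner boundary of the end. Extend $f(h)$ by this constant. Then $\operatorname{sgn}(\mu-\gamma)\mathcal Lf(h)\ge0$, with strict inequality outside a compact set $K$.

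Solve $\mathcal L\xi=\operatorname{sgn}(\mu-\gamma)$ on a bounded neighbourhood of $K$, and cut $\xi$ off outside $K$. For small $s>0$, the function $\zeta(f(h)+s\xi)$ is positive and satisfies (2.2) on all of $\Gamma_\pm$. Its homogeneous extension equals $Z$ near $\mathcal C$, so it is smooth. ∎

## 3. An almost minimal entire graph

In this section $F$ is as in Theorem 1. Functions of $x$ are regarded as functions of $X$.

**Proposition 3.1.** *There are $\gamma\in(\mu,\mu^*)$, $\theta>0$ and $\varphi\in C^\infty(\mathbb R^4)$, with $\varphi=w+o(r^{1+\mu})$, whose upward oriented graph $\Sigma$ has the following properties.*

*(i) If $L_k\to\infty$ and $z_k/L_k^{1+\mu}\to t\in\mathbb R$, then $(\Sigma-z_ke_5)/L_k\to\Gamma_t\times\mathbb R$ smoothly, with multiplicity one, on compact subsets of $\{r>0\}$.*

*(ii) $\mathcal M(\Sigma)=O_*(r^{-2-\gamma})$.*

*(iii) $\nu_z:=\nu\cdot e_5\ge c\,r^{\theta-\gamma}$ for large $r$.*

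Let $\hat J$ be the Jacobi operator of $\mathcal C\times\mathbb R$. It commutes with translations in $z$ and equals $J_{\mathcal C}$ on functions of $x$. It may contain mixed derivatives. We first solve $\hat Jv=f$ with growing weights.

**Lemma 3.2.** *Let $\mu<\gamma<\mu^*$ and $0<b<b'$. Let $f=O_*(|X|^{b-2-\gamma})$ on $\mathcal C\times\mathbb R$ be supported in $\{|z|\le Ar\}$. Then there is $v=O_*(|X|^{b'}r^{-\gamma})$ with $\hat Jv=f$ for large $|X|$. The same statement holds on $\mathcal C$, with $z$ omitted.*

*Proof.* We treat $\mathcal C\times\mathbb R$; for $\mathcal C$, delete $z$ throughout. Let $D_R$ be the part of $\mathcal C\times\mathbb R$ where $r,|z|<R$. Let $\mathcal B$ be the Banach space of solutions of $\hat Jv=0$ in $D_1$ with $\|v\|=\sup r^\gamma|v|<\infty$. Define $Tv(X)=2^{-\gamma}v(X/2)$, so that

$$\|T^jv\|=\sup_{D_{2^{-j}}}r^\gamma|v| .$$

*The operator $T$ is compact.* Fix $\mu<\gamma_1<\gamma<\gamma_2<\mu^*$. Let $\|v\|\le1$ and $|z_0|\le1/2$. On $D_1$ we have $\hat J\big((z-z_0)^2Z_\gamma\big)\le Cr^{-1-\gamma}$. Choose first $A_2$ and then $A_1$ large. For every $s>0$, the function

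$$A_1Z_{\gamma_1}+A_2(z-z_0)^2Z_\gamma+sZ_{\gamma_2}$$

is then a supersolution that dominates $|v|$ near $r=0$, $r=1$ and $|z|=1$. Letting $s\to0$ and setting $z=z_0$ gives $|v|\le Cr^{-\gamma_1}$ on $D_{1/2}$. Together with interior estimates, this proves compactness.

*Splitting.* Choose $b''\in(b,b')$ such that $T$ has no eigenvalue of modulus $2^{-b''}$. Riesz–Schauder theory gives an invariant splitting $\mathcal B=\mathcal B_1\oplus\mathcal B_2$ with

$$\|T^j|_{\mathcal B_1}\|\le C2^{-jb''},\qquad \|(T|_{\mathcal B_2})^{-j}\|\le C2^{jb''}.$$

Each $p\in\mathcal B_2$ extends to a Jacobi field on $\mathcal C\times\mathbb R$, by the consistent formulas $p(X)=2^{-j\gamma}(T^{-j}p)(2^{-j}X)$ on $D_{2^j}$. The extension satisfies $|p|\le C\|p\|\,|X|^{b''}r^{-\gamma}$ for $|X|\ge1$.

*Solving.* Suppose first that $|f|\le1$ and that $f$ is supported in $\{2\le|X|\le8,\ |z|\le Ar\}$. By (L) there is a solution with $|v|\le CZ_\gamma$. Subtract the extension of the $\mathcal B_2$-component of $v|_{D_1}$. This gives a solution with $|v|\le C|X|^{b''}r^{-\gamma}$ everywhere.

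For general $f$, cut it off in a bounded set, decompose it dyadically, and rescale. The $k$-th piece has a solution bounded by $C2^{k(b-b'')}|X|^{b''}r^{-\gamma}$. Sum over $k\ge0$ and apply Schauder estimates. ∎

### Proof of Proposition 3.1

**Step 1: a first approximation.** Put $\lambda=|z|^{1/(1+\mu)}$ and $s=|z|r^{-1-\mu}$, and fix a large $M$. Over $\mathcal C\cap\{r\ge M\lambda/2\}$, the leaf $\Gamma_z$ is the graph of $h=-z\psi+\mathcal R$. By (A3) and scaling, there is $\delta\in(0,1)$ such that

$$|z|^j r^k|\partial_z^j\nabla^k\mathcal R|\le C_{jk}\,r\,s^{1+\delta}. \tag{3.1}$$

Put $\eta=\mu\delta/4$. The function $\hat J(z\psi)$ is independent of $z$ and homogeneous of degree $-1-\mu$. Lemma 3.2 on $\mathcal C$ therefore gives $\psi_1(x)=O_*(r^{1-\mu+\eta})$ with $\hat J(-z\psi+\psi_1)=0$ for large $r$.

For large $|X|$, define $\Sigma_0$ by starting from $\bigcup_z\Gamma_z\times\{z\}$ and replacing $h$, on $\{r\ge M\lambda\}$, by

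$$v_0=-z\psi+\chi(|z|/r)\,\mathcal R+\chi\big(r/(M\lambda)\big)\,\psi_1 .$$

The last cutoff is understood to equal $1$ at $z=0$. This is a smooth embedded hypersurface. It satisfies (i) and $|z|\le Cr^{1+\mu}$. We claim that

$$\mathcal M(\Sigma_0)=O_*(|X|\,r^{-2-\gamma_0}),\qquad \gamma_0=\mu+\mu\delta/2. \tag{3.2}$$

We check this in three regions.

*Region $r\le4M\lambda$.* Here $|X|\asymp r^{1+\mu}$. After rescaling by $1/r$, the hypersurface $\Sigma_0$ is within $O(r^{-\mu+\eta})$ of a minimal cylinder in every $C^k$. So $\mathcal M=O_*(r^{-1-\mu+\eta})$, which implies (3.2).

*Region $|z|\le4r$.* Here $|X|\asymp r$, and

$$\mathcal M=\hat J\big(\chi(|z|/r)\mathcal R\big)+Q(v_0)=O_*(r^{-1-\mu-\mu\delta}+r^{-1-2\mu+2\eta}).$$

*Region $|z|\ge3r$, $r\ge3M\lambda$.* Near a point of height $z_0$, freeze the slice: let $h^0=h(\cdot,z_0)$ and $\mathcal R^0=\mathcal R(\cdot,z_0)$. Then $\hat Jh^0+Q(h^0)=0$ and $h^0=O_*(rs)$. Also

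$$v_0-h^0=\big[-(z-z_0)\psi+\psi_1\big]+(\mathcal R-\mathcal R^0).$$

The bracket is a Jacobi field and is $O_*(r^{1-\mu+\eta})$. By (3.1), $\mathcal R-\mathcal R^0=O_*(r^{1-\mu}s^\delta)$. Since $r^{-\mu}\le s\le1$, estimate (2.1) gives $\mathcal M=O_*(r^{-1-\mu+2\eta}s^\delta)$. Finally $s^\delta\le(|z|/r)\,r^{-\mu\delta}$, which proves (3.2).

We record two consequences of (i) and $|z|\le Cr^{1+\mu}$, valid on any hypersurface with these properties. By compactness, the second fundamental form is $O_*(1/r)$, and (2.2) holds for large $r$. Differentiating $|z|^b$ then shows that, for $|b|\le1$ and $A$ large,

$$\operatorname{sgn}(\mu-\gamma)\,J(|z|^bZ_\gamma)\ge c\,|z|^br^{-2-\gamma}\quad\text{on }\{|z|>Ar\}. \tag{3.3}$$

Note that $r\ge cA^{1/\mu}$ is large on this set.

**Step 2: improving the error.** Fix $\gamma\in(\mu,\min\{\gamma_0,\mu^*\})$ and put $\beta=(\gamma-\mu)/2$.

*Claim.* There is $\theta>0$ with the following property. If $\beta<b<b'\le1$ and $f=O_*(|X|^br^{-2-\gamma})$ on $\Sigma_0$, then there is $v'=O_*(|X|^{b'}r^{-\gamma})$ with

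$$Jv'+f=O_*(|X|^{b'-\theta}r^{-2-\gamma}).$$

To prove this, use (3.3) and (L) to solve $Jv_1=-f$ in $\{|z|>Ar\}$ with $|v_1|\le C|z|^bZ_\gamma$. Replace $v_1$ by $\chi(|z|/(2Ar))v_1$. Then $f_1=f+Jv_1$ is $O_*(|X|^{b-2-\gamma})$ and is supported in $\{|z|\le4Ar\}$.

Fix $\sigma>0$ with $\theta_1:=(1-\sigma)(1+\mu-\eta)-1>0$. Where $r\ge|X|^{1-\sigma}$, the hypersurface $\Sigma_0$ is the graph over $\mathcal C\times\mathbb R$ of $v_0=O_*(r|X|^{-\theta_1})$. We identify the two there. After rescaling by $1/r$, the coefficients of $J-\hat J$ are $O(|X|^{-\theta_1})$ in every $C^k$.

Lemma 3.2, with $\gamma-\beta$ and $b-\beta$ in place of $\gamma$ and $b$, solves $\hat Jv_2=-f_1$ with

$$v_2=O_*\big(|X|^{b'}r^{-\gamma}(r/|X|)^\beta\big).$$

Take $v'=v_1+\chi(r/|X|^{1-\sigma})v_2$. The cutoff error gains a factor $|X|^{-\sigma\beta}$, and the change of operator gains $|X|^{-\theta_1}$. This proves the claim.

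Every correction is $O_*(|X|r^{-\gamma})$, and after decreasing $\theta$,

$$|X|r^{-1-\gamma}\le Cr^{\mu-\gamma}\le C|X|^{-\theta}.$$

So by (2.1) the nonlinear error also gains $|X|^{-\theta}$.

Since $\gamma<\gamma_0$, estimate (3.2) gives $\mathcal M(\Sigma_0)=O_*(|X|^br^{-2-\gamma})$ for some $b<1$. Apply the claim repeatedly, with $f$ the mean curvature of the current normal graph over $\Sigma_0$ and $b'\le b+\theta/2$. Each application lowers $b$ by at least $\theta/2$, so after finitely many steps $b\le\beta$.

We obtain a normal graph $\Sigma$ over $\Sigma_0$, of a function $v=O_*(|X|r^{-\gamma})$. It satisfies (i) and $|z|\le Cr^{1+\mu}$. It satisfies (ii) with the exponent $\gamma-\beta(1+\mu)>\mu$. From now on $\gamma$ denotes this smaller exponent.

**Step 3: $\Sigma$ is a graph.** Fix $\eta'\in(0,\mu)$ with $\mu+\mu\eta'<\gamma$, and take $A$ large. In $\{|z|\le Ar\}$ we have $\partial_zv_0=-\psi+o(r^{-\mu})$ and $\nabla v=O(r^{-\gamma})$. Hence $\nu_z\ge cr^{-\mu}$ there, for large $r$.

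Translation invariance gives $J\nu_z=-e_5\cdot\nabla\mathcal M=O(r^{-3-\gamma})$. On $\Sigma\cap\{|z|>Ar\}$ consider

$$U=\nu_z+(C+s|z|)Z_\gamma-c'|z|^{-\eta'}Z_{\mu-\eta'},\qquad s>0 .$$

For $c'$ small and $C$ large, independently of $s$, we have $U\ge0$ on the boundary, and $JU<0$ by (3.3). Also $U\to+\infty$ at infinity, because $\gamma<1$. By (L), $U\ge0$. Letting $s\to0$ and using $|z|\le Cr^{1+\mu}$ gives

$$\nu_z\ge cr^{-\mu-\mu\eta'}-Cr^{-\gamma}.$$

This proves (iii).

Vertical projection is now a proper local diffeomorphism onto the simply connected set $\{r>R_0\}$. So over this set $\Sigma$ is a finite union of graphs. By (i), each is the graph of a function $w+o(r^{1+\mu})$, and by multiplicity one there is only one. Extend this function smoothly to $\mathbb R^4$, after increasing $R_0$. ∎

## 4. Barriers

Sections 4 and 5 treat two cases at once.

- $N=5$. Here $\Sigma$ and $\gamma$ come from Proposition 3.1, and $\rho=(r^{2+2\mu}+z^2)^{1/(2+2\mu)}$.
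- $N=4$. Here $\Sigma$ is a fixed leaf, $\gamma\in(\mu,\mu^*)$, $\rho=r$, and $z$ is omitted. Property (i) holds with limit $\Gamma_0$.

In both cases $\rho\asymp r$ on the end of $\Sigma$. On $\{\rho\ge1\}$, the function $\rho$ is $C^2$ and $|D\rho|+\rho|D^2\rho|\le C$. Constants are independent of $\varepsilon\in(0,1]$.

Let $d$ be the signed distance to $\Sigma$ in the norm dual to $F$, positive on the side of $\nu$. Then $F(Dd)=1$ almost everywhere. By (i), there is $c_0>0$ such that $d$ is smooth in the tube $\{|d|<c_0\rho\}$ for large $\rho$. There $|D^kd|\le C_k\rho^{1-k}$, and $Dd$ equals $\nu/F(\nu)$ evaluated at the nearest point.

Put $\tau=\varepsilon/\rho$ and $\ell=A_0\log(1/\tau)$. Choose $A_0$ so large that $q-\operatorname{sgn}t$, $q'$ and $q''$ are $O(\tau^5)$ for $|t|\ge\ell$. Define

$$P(t,X)=q(t)+\chi(|t|/\ell)\big(\operatorname{sgn}t-q(t)\big),\qquad g(X)=P(d/\varepsilon,X).$$

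The function $P$ is nondecreasing in $t$ and equals $\operatorname{sgn}t$ for $|t|\ge2\ell$.

**Lemma 4.1.** *There are $c_1,C_1,L_0>0$ such that for every $L\ge L_0$ there are $C^2$ functions $V_L^\pm$ on $\{\rho>L/2\}$, jointly continuous in $(L,X)$, with the following properties. Write $\Delta=L^{1+\gamma}\rho^{-\gamma}$.*

*(a) $\mathcal N(V_L^-)\le0\le\mathcal N(V_L^+)$ weakly.*

*(b) $V_L^-<g<V_L^+$.*

*(c) $V_L^+\le q\big((d+C_1\Delta)/\varepsilon\big)+2\tau^4$ and $V_L^-\ge q\big((d-C_1\Delta)/\varepsilon\big)-2\tau^4$.*

*(d) On $\{\rho=L\}$, we have $V_L^+>1$ where $d\ge-c_1L$, and $V_L^-<-1$ where $d\le c_1L$.*

*Proof.* We construct $V^+$; the construction of $V^-$ reverses the signs.

*The displaced hypersurface.* Let $S$ be the normal graph of $-\kappa L^{1+\gamma}Z_\gamma$ over $\Sigma\cap\{\rho>L/4\}$. Fix $\kappa\ll c_0$ small, and then take $L_0$ large. By (2.1), (2.2) and (ii),

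$$\mathcal M(S)\ge\big(c\kappa L^{1+\gamma}-C\kappa^2L^{1+\gamma}-C\big)\rho^{-2-\gamma}\ge c'\Delta\rho^{-2}. \tag{4.1}$$

The signed distance $d_S$ to $S$ is smooth in the tube, with the same derivative bounds as $d$. Differentiating the distance along the intermediate normal graphs gives

$$c\Delta\le d_S-d\le C\Delta. \tag{4.2}$$

Let $\pi$ be the nearest point projection onto $S$. Taylor expansion along its fibres gives

$$\operatorname{div}a(Dd_S)=-\mathcal M(S)\circ\pi+b\,d_S+O(d_S^2\rho^{-3}),$$

where $b=b\circ\pi$ and $|D^kb|\le C_k\rho^{-2-k}$.

*The profile.* Define $Y$ by $Y(0)=0$ and

$$Y'(t)=-q'(t)^{-2}\int_{-\infty}^tsq'(s)^2ds.$$

Then $Y''+2(q''/q')Y'=-t$. By the normalization of $q$, we have $|Y|+|Y'|+|Y''|\le C(1+t^2)$. The function $q''/q'$ is bounded and Lipschitz.

Write $t=d_S/\varepsilon$. Where $|t|\le3\ell$, set

$$v=t+\varepsilon^2bY(t),\qquad V^+=P(v,X)+\tau^4.$$

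Elsewhere set $V^+=\pm1+\tau^4$, according to the side of $S$.

We have $|v-t|\le C\tau^2\ell^2\le C\rho^{-\gamma}\ll\Delta/\varepsilon$, and $\varepsilon\ell\ll\rho$. So (b), (c) and (d) follow from (4.2) and the monotonicity of $P$.

*Proof of (a).* Since $a$ is Lipschitz and $V^+\in C^2$, it suffices to verify the inequality almost everywhere. Put $f=\varepsilon v$. By homogeneity,

$$\mathcal N(q(v))=-q'(v)\Big[\varepsilon\operatorname{div}a(Df)+\frac{q''}{q'}(v)\big(F(Df)^2-1\big)\Big].$$

Up to errors $O(\tau^3\ell^C)$,

$$Df=(1+\varepsilon^2bY')Dd_S,\qquad \varepsilon D^2f=\varepsilon D^2d_S+\varepsilon^2bY''\,Dd_S\otimes Dd_S .$$

Recall that $D^2H$ is homogeneous of degree zero and $D^2H(p)[p,p]=F(p)^2$. The bracket therefore equals

$$-\varepsilon\mathcal M(S)\circ\pi+\varepsilon^2b\Big(t+Y''+2\frac{q''}{q'}Y'\Big)+O(\tau^3\ell^C).$$

The middle term vanishes. Since $\gamma<1$, we have $\tau^3\ell^C\le C\varepsilon\rho^{-2-\gamma}$. For large $L_0$, inequality (4.1) gives

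$$\mathcal N(q(v))\ge\tau^{2+\gamma}q'(v). \tag{4.3}$$

Suppose $|v|\le\ell$, so that $V^+=q(v)+\tau^4$. We have

$$|D^2H(p+\xi)-D^2H(p)|\le C|\xi|/|p|,\qquad \varepsilon|D^2(q(v))|\le C|D(q(v))|.$$

So adding $\tau^4$ changes the divergence term of $\mathcal N$ by $O(\varepsilon|D\tau^4|+\varepsilon^2|D^2\tau^4|)=O(\tau^5)$. Thus

$$\mathcal N(V^+)\ge\tau^{2+\gamma}q'(v)+W'(q(v)+\tau^4)-W'(q(v))-C\tau^5 .$$

If $q(v)$ is near $\pm1$, the difference of the $W'$ terms is at least $c\tau^4$. Otherwise $q'(v)\ge c$ and the first term dominates. In both cases the right side is positive.

In the remaining region, $V^+-(\pm1+\tau^4)$ and $\varepsilon^2D^2V^+$ are $O(\tau^5)$. Hence $\mathcal N(V^+)=W''(\pm1)\tau^4+O(\tau^5)>0$. ∎

## 5. Minimizers between the barriers

For $R\ge L_0$, let $u_R$ minimize the energy in $\{\rho<R\}$, with $u_R=g$ on $\{\rho\ge R\}$. By truncation we may take $|u_R|\le1$. The function $u_R$ is continuous and solves (1.1) in $\{\rho<R\}$. The barriers exist only in an exterior region, so we must exclude contact on its inner boundary.

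Let $\Phi(s)=\int_{-1}^s\sqrt{2W}$. For a $1$-Lipschitz function $\xi$, put

$$T_h=q\big((\xi-h)/\varepsilon\big)+\varepsilon^{10}.$$

Then $e(T_h)\le Cq'\big((\xi-h)/\varepsilon\big)^2/\varepsilon+C\varepsilon^{19}$. Let $s_1<s_2$ with $s_2\in[-1,1]$, and let $I$ be an interval. At each point, changing variables in $h$ gives

$$\frac1{|I|}\int_I e(T_h)\,\mathbf 1_{\{s_1<T_h<s_2\}}\,dh\le\frac C{|I|}\min\{\Phi(s_2),\,s_2-s_1\}+C\varepsilon^{19}. \tag{5.1}$$

The next lemma is a one-sided form of the density estimate of Caffarelli and Córdoba [CC].

**Lemma 5.1.** *Let $B$ be a fixed ball and let $\varepsilon\to0$ along a sequence. Suppose that $u=u_\varepsilon:B\to[-1,1]$ tends to $-1$ in $L^1(B)$. Suppose also that $u$ minimizes the energy among its compactly supported modifications $\tilde u$ with $-1\le\tilde u\le u$. Then eventually $u+1\le C\varepsilon^5$ on $\frac14B$.*

*Proof.* Take $B=B_1$ and put $m(s)=\int_{B_s}\Phi(u)$. Let $\frac12\le s<s+\sigma\le1$ with $\sigma\ge\sqrt\varepsilon$. Compare $u$ with $\min\{u,T_h\}$, where $\xi=|X|$, and average over $h\in(s+\sigma/3,s+2\sigma/3)$. By (5.1),

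$$E:=\int_{B_s\cap\{u>-1+2\varepsilon^{10}\}}e(u)\le C\sigma^{-1}m(s+\sigma)+C\varepsilon^{19}.$$

The set $\{u>-\frac12\}$ has small measure. The coarea formula and the relative isoperimetric inequality therefore give $|\{u>0\}\cap B_s|\le CE^{N/(N-1)}$. Where $u\le0$ we have $\Phi(u)\le CW(u)$. Since $N\le5$ and $m$ is bounded,

$$m(s)\le CE^{5/4}+C\varepsilon E+C\varepsilon^{20}.$$

Put $m_j=m(\frac12+2^{-j-1})$. As long as $2^{-j-2}\ge\sqrt\varepsilon$, we obtain

$$m_{j+1}\le C4^jm_j^{5/4}+C\sqrt\varepsilon\,m_j+C\varepsilon^{19}.$$

In this range $2^{-30j}\ge\varepsilon^{15}$. For a small fixed $\delta>0$ and all small $\varepsilon$, induction gives $m_j\le\delta2^{-30j}$. The last step yields

$$\int_{B_{1/2}}(u+1)^2\le Cm(\tfrac12)\le C\varepsilon^{15}.$$

The variations $u-s\zeta^2(u-k)_+$, with $k\ge-1$, $\zeta$ a cutoff and $s>0$ small, are allowed. Since $|W'(u)|\le C(u+1)$, they give Caccioppoli's inequalities at scale $\varepsilon$. De Giorgi's local bound then gives $(u+1)^2\le C\varepsilon^{15-N}\le C\varepsilon^{10}$ on $B_{1/4}$. ∎

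**Lemma 5.2.** *There is $L_1\ge L_0$, independent of $R$ and $\varepsilon$, with the following property. If $L_1\le L\le R$ and $V_L^-\le u_R\le V_L^+$ on $\{\rho\ge L\}$, then both inequalities are strict on $\{\rho=L\}$.*

*Proof.* The two inequalities are treated in the same way. Suppose there are $L_k\to\infty$, $R_k\ge L_k$, $\varepsilon_k\le1$, and points $X_k=(x_k,z_k)$ with $\rho(X_k)=L_k$ at which $u_{R_k}=V^+_{L_k}$. By Lemma 4.1(d) and the definition of $V^+$,

$$d(X_k)<-c_1L_k,\qquad u_{R_k}(X_k)\ge-1+(\varepsilon_k/L_k)^4. \tag{5.2}$$

**Step 1: rescaling.** Apply $X\mapsto(X-z_ke_5)/L_k$. Write $u$ and $g$ for the rescaled functions, and write $\varepsilon$ for $\varepsilon_k/L_k$, which tends to $0$. Pass to a subsequence with $x_k/L_k\to x_*$ and $z_k/L_k^{1+\mu}\to t$. If $N=4$, set $t=0$.

Every compact subset of $\{w>t\}$ eventually lies on the negative side of the rescaled $\Sigma$, and every compact subset of $\{w<t\}$ on the positive side. For $N=5$ this follows from $\varphi=w+o(r^{1+\mu})$. By (5.2), $w(x_*)>t$. Choose $t<t''<t'<w(x_*)$ with $t'\ne0$.

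Let $d'$ be the signed distance to $\Gamma_{t'}\times\mathbb R$, and put $U=q(d'/\varepsilon)+\varepsilon$. On bounded subsets of $\{w\le t''\}$, eventually $U\ge1$. On bounded subsets of $\{w\ge t''\}$, eventually $g=-1$ outside the domain of minimization. Hence, on any bounded set, eventually

$$u\le U\quad\text{outside the domain of minimization}. \tag{5.3}$$

For large $M$, points of $\{r=M,\ w\ge t''\}$ are at distance at least $cM^{-\mu}$ from $\{w\le t\}$. The rescaled shift in Lemma 4.1(c) is at most $C_1M^{-\gamma}$ there. Since $\gamma>\mu$, we can fix $M>|x_*|+1$ such that, for $z$ in any bounded interval, eventually

$$u\le U\quad\text{on }\{r=M\}. \tag{5.4}$$

**Step 2: calibration.** Let $\Xi=DF(\nu(x),0)$, where $\nu$ is the normal field of the foliation. This field is bounded, continuous on $\{r>0\}$, and divergence free off $\overline{\mathcal C}\times\mathbb R$. So it is divergence free in distributions.

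We have $\Xi\cdot p\le F(p)$, with equality only if $p$ is a nonnegative multiple of $(\nu,0)$. Define

$$\hat e(v)=e(v)-\Xi\cdot D\Phi(v).$$

Then

$$0\le F(D\Phi(v))-\Xi\cdot D\Phi(v)\le\hat e(v)\le2e(v).$$

Since $\operatorname{div}\Xi=0$, we may use $\hat e$ in place of $e$ in energy comparisons. Moreover,

$$\hat e(U)=\frac{\big(q'-\sqrt{2W(U)}\big)^2}{2\varepsilon}+\frac{q'\sqrt{2W(U)}}\varepsilon\,(1-\Xi\cdot Dd'),$$

where $q'$ is evaluated at $d'/\varepsilon$. Here $\sqrt{2W(U)}=q'+O(\varepsilon)$, and $\Xi\cdot Dd'=1$ on $\Gamma_{t'}\times\mathbb R$. So $\hat e(U)\to0$ in $L^1_{\rm loc}$.

Let $\bar u=\max\{u,U\}$ for $r<M$, and $\bar u=U$ for $r\ge M$. Fix $j>1$, and take $\xi=|z|$ and $h\in(j,j+1)$. By (5.3) and (5.4), the function $\min\{u,\max\{U,T_h\}\}$ is a competitor for $u$ in $\{r<M,\ |z|<j+2\}$. Also $T_h<U$ for $|z|\le j-1$. Averaging in $h$ and using (5.1), we get

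$$\int_{\{r<M,\,|z|<j-1\}}\hat e(\bar u)\le o(1)+C\int_{\{r<M,\ j-1<|z|<j+2\}}(u-U)_+ . \tag{5.5}$$

If $N=4$, use the competitor $\min\{u,U\}$; the last integral is then absent.

**Step 3: the limit.** For a cutoff $\zeta\ge0$,

$$\int\zeta F(D\Phi(\bar u))\le\int\zeta\hat e(\bar u)-\int\Phi(\bar u)\,\Xi\cdot D\zeta. \tag{5.6}$$

Thus $\Phi(\bar u)$ is bounded in $BV_{\rm loc}$, and along a subsequence $\bar u\to u_\infty$ in $L^1_{\rm loc}$.

Let $O=\{w>t',\ w\ne0\}$ and $f=\Phi(u_\infty)$. Let $\mathfrak m_f=F(Df)-\Xi\cdot Df$, a nonnegative measure on $O$. Then $f=0$ on $O\cap\{r>M\}$. By (5.5) and lower semicontinuity,

$$\mathfrak m_f(O\cap\{|z|<j-1\})\le C\int_{O\cap\{j-1<|z|<j+2\}}(1+u_\infty). \tag{5.7}$$

We use the following observation: if $\tilde f\in BV_{\rm loc}(O)$ vanishes for $r>M$ and $\mathfrak m_{\tilde f}=0$, then $\tilde f=0$. Indeed, $D\tilde f$ is normal to the leaves $\Gamma_s\times\mathbb R$ that make up $O$. So $\tilde f$ is constant along them. These leaves are connected and reach $\{r>M\}$.

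For $N=4$ this already gives $f=0$ on $O$. For $N=5$, the right side of (5.7) is bounded in $j$, so $\mathfrak m_f$ is finite. By the analogue of (5.6) for $f$, the vertical translates of $f$ are bounded in $BV_{\rm loc}(O)$. Any limit $\tilde f$ of translates going to $\pm\infty$ has $\mathfrak m_{\tilde f}=0$, and so vanishes. The right side of (5.7) therefore tends to $0$ as $j\to\infty$. Hence $\mathfrak m_f=0$, and again $f=0$ on $O$.

It follows that $u\to-1$ in $L^1$ on a ball $B\Subset\{w>t',\ r<M\}$ centred at $(x_*,0)$. On the part of $B$ outside the domain of minimization, $u=g=-1$. So Lemma 5.1 applies and gives $u+1\le C\varepsilon^5$ on $\frac14B$. This contradicts (5.2). ∎

**Proposition 5.3.** *For every $\varepsilon\in(0,1]$ there is a global minimizer $u:\mathbb R^N\to(-1,1)$ such that, on $\{\rho\ge L_1\}$,*

$$q\Big(\frac{d-C\rho^{-\gamma}}\varepsilon\Big)-2\tau^4\le u\le q\Big(\frac{d+C\rho^{-\gamma}}\varepsilon\Big)+2\tau^4 . \tag{5.8}$$

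*The constants $C$ and $L_1$ do not depend on $\varepsilon$.*

*Proof.* Fix $R>L_1$. Consider the set of $L\in[L_1,R]$ for which $V_L^-<u_R<V_L^+$ on the compact set $\{L\le\rho\le R\}$. It contains $R$ by Lemma 4.1(b), and it is open by continuity.

It is also closed. At a limit point $L$, the weak inequalities hold on $\{\rho\ge L\}$. They are strict on $\{\rho=R\}$ by Lemma 4.1(b), and on $\{\rho=L\}$ by Lemma 5.2. By the strong maximum principle, they are strict in between.

So the set contains $L_1$. Let $R\to\infty$. A subsequence of $u_R$ converges in $C^1_{\rm loc}$ to a global minimizer $u$, and Lemma 4.1(c) gives (5.8). Since $u$ is nonconstant, the strong maximum principle gives $|u|<1$. ∎

## 6. Proofs of Theorems 1 and 2

For fixed $\varepsilon$, estimate (5.8) gives

$$|u-q(d/\varepsilon)|\le C_\varepsilon\rho^{-\gamma}\quad\text{on }\{\rho\ge L_1\}. \tag{6.1}$$

### Proof of Theorem 2

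Apply Proposition 5.3 with $\Sigma=\Gamma_t$. Distinct leaves are at distance $\asymp r^{-\mu}$ from each other at infinity. Since $\gamma>\mu$, estimate (6.1) shows that the minimizers are distinct.

Also $u(Lx)\to-\operatorname{sgn}w(x)$ off $\overline{\mathcal C}$ as $L\to\infty$. If $u$ were one-dimensional, $\overline{\mathcal C}$ would be a hyperplane. Positive homogeneous Jacobi fields on a punctured hyperplane of $\mathbb R^4$ have degree $0$ or $-1$, which contradicts (A2). ∎

### Proof of Theorem 1

Let $u=u_\varepsilon$ be given by Proposition 5.3 with $N=5$.

**Limits.** Since $\Sigma$ is an entire graph, $d$ is nondecreasing in $z$, and $d\to\pm\infty$ as $z\to\pm\infty$, locally uniformly in $x$. By (6.1), $u\to\pm1$ in the same sense.

**Monotonicity.** Here constants may depend on $\varepsilon$. Choose $\delta_1>0$ such that $W''\ge c>0$ within $\delta_1$ of $\pm1$. For $h>0$ put

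$$u^h=u(\cdot+he_5),\qquad I_h=\{u>-1+\delta_1\}\cap\{u^h<1-\delta_1\}.$$

*Fact 1. If $u\le u^h$ on $I_h$, then $u\le u^h$ everywhere.*

Wherever $u>u^h$, both values lie within $\delta_1$ of the same well. So $v=(u-u^h)_+$ is a bounded weak subsolution of $-\varepsilon^2\operatorname{div}(ADv)+cv\le0$. Testing with $ve^{-\beta|X|}$, for small $\beta>0$, gives $v=0$.

*Fact 2. For each $h_0>0$ there is $R(h_0)$ such that $u<u^h$ on $I_h\cap\{r\ge R(h_0)\}$ for all $h\ge h_0$.*

Let $X\in I_h$ with $r$ large. By (6.1), $-C\le d(X)\le d(X+he_5)\le C$. So the vertical segment between these two points stays within bounded distance of $\Sigma$. On it $\partial_zd\ge cr^{\theta-\gamma}$, by Proposition 3.1(iii). Therefore, for large $r$,

$$u^h(X)-u(X)\ge ch_0r^{\theta-\gamma}-Cr^{-\gamma}>0 .$$

For large $h$, the limits show that $I_h\cap\{r\le R(1)\}$ is empty. By the two facts, $u\le u^h$ for all large $h$. Let $h_*$ be the infimum of those $h_1>0$ such that $u\le u^h$ for all $h\ge h_1$.

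Suppose $h_*>0$. The limits exclude $u\equiv u^{h_*}$, so $u<u^{h_*}$ by the strong maximum principle. For $h\in[h_*/2,h_*]$, the sets $I_h\cap\{r\le R(h_*/2)\}$ lie in one compact set. On that set $u<u^h$ for $h$ near $h_*$. The two facts give $u\le u^h$ everywhere for such $h$, a contradiction.

Thus $h_*=0$. Harnack's inequality for $(u^h-u)/h$ passes to the limit $h\to0$ and gives $\partial_zu>0$. In particular, $u$ is smooth and each of its level sets is an entire smooth graph.

**The level set.** On $\{u=q(0)\}\cap\{\rho\ge C\}$, estimate (5.8) gives $|d|\le C\rho^{-\gamma}$, uniformly in $\varepsilon$. Integrating $\partial_zd\ge cr^{\theta-\gamma}$ from $\Sigma$ gives

$$|\varphi_\varepsilon-\varphi|\le Cr^{-\theta}\quad\text{for }r\ge C. \tag{6.2}$$

So $\varphi_\varepsilon=w+o(r^{1+\mu})$ is not affine. This proves (a).

**The limit $\varepsilon\to0$.** We use three standard results.

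1. By $\Gamma$-convergence [Bo], global minimizers with $|u_\varepsilon|\le1$ subconverge in $L^1_{\rm loc}$ to $\mathbf 1_E-\mathbf 1_{E^c}$, where $E$ locally minimizes $\int_{\partial^*E}F(\nu)$.
2. If such a set differs from a half-space in $B_1$ only within a sufficiently thin slab around the bounding hyperplane, then its boundary is smooth in $B_{1/2}$ [SSA].
3. The $F$-minimal graph equation on a ball has a smooth solution for all smooth boundary data [GT, Theorem 11.5]. The bounded slope condition required there holds on balls.

Let $E$ be a limit as in (1). It is preserved by upward translations. By (6.2), $\partial E\cap\{r>C\}$ lies in $\{|z-\varphi|\le Cr^{-\theta}\}$. The curvature of $\Sigma$ tends to zero at infinity, so by (2), $\partial E$ is smooth for large $r$.

There $\nu_z\ge0$ is a Jacobi field. It cannot vanish on a component, since that component would contain a vertical line. So $\nu_z>0$, and $\partial E$ is a smooth graph for large $r$.

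On any large ball $B\subset\mathbb R^4$, let $\varphi_B$ be the solution from (3) with the boundary values of this graph. By (5.8), $E$ agrees with $\{z>\varphi_B\}$ in $B\times\mathbb R$ for large $|z|$. The field $DF(-D\varphi_B,1)$ calibrates $\{z>\varphi_B\}$. Since $E$ is minimizing, it is calibrated too. So $\mathbf 1_E$ is a monotone function of $z-\varphi_B$, and the boundary values give $E=\{z>\varphi_B\}$ in $B\times\mathbb R$.

Hence $E=\{z>\varphi_0\}$ for a smooth entire $F$-minimal graph with $|\varphi_0-\varphi|\le Cr^{-\theta}$ for large $r$. By the maximum principle there is only one such graph, so the limit does not depend on the subsequence.

By Lemma 5.1 and its counterpart at the well $+1$, we have $u_\varepsilon\to\pm1$ locally uniformly off $\partial E$. Thus $\varphi_\varepsilon\to\varphi_0$ locally uniformly. Together with (6.2), this proves (b). ∎

## 7. Proof of Theorem 3

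The polynomial $F_N^{10}$ has positive definite Hessian away from $0$, so $F_N$ is a norm. Let $G=F_4$ and write $x=(x',x'')\in\mathbb R^2\times\mathbb R^2$. As in Morgan [Mo] and [MY], we use the cone $\mathcal C=\{|x'|=|x''|\}$, which is $G$-minimal by symmetry. The leaves come from a phase plane argument in the style of [BDG].

### The cone

Put $f(\tau)=G(\tau,0,1,0)$ and

$$m(\tau)=\frac{f'}{f-\tau f'}=\frac{\tau^9+k\tau}{1+k},\qquad k=10^{-3}(1+\tau^2)^4 .$$

The function $m$ is odd, and $m'=ff''/(f-\tau f')^2>0$. Also $m(1)=1$, and

$$m_1:=m'(1)=1+8/1.016\in(8,9).$$

On $\mathcal C$, the radial eigenvalue of $\Psi$ is $2f''(1)/f'(1)=m_1$ times each angular eigenvalue. Let $\Delta_{\mathbb T}$ be the Laplacian in the two polar angles. Then

$$J_{\mathcal C}=c\,r^{-2}\big[m_1\big((r\partial_r)^2+r\partial_r\big)+2\Delta_{\mathbb T}+2\big]. \tag{7.1}$$

Let $\mu\in(0,\frac12)$ solve $\mu(1-\mu)=2/m_1$, so that $\mu\approx0.343$. Then $r^{-\mu}$ and $r^{\mu-1}$ are Jacobi fields. This is (A2), with $\mu^*=1-\mu$.

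We will need the inequality

$$m(\tau)\le\max\{1/9,\ \tau^8\}\qquad(0\le\tau\le1). \tag{7.2}$$

On this interval $k\le0.016$. For $\tau\le3/4$ we have $m\le(3/4)^9+0.016<1/9$. For $\tau\ge3/4$ we have $\tau^7>0.13>7k$, and so

$$(1+k)(\tau^8-m)=\tau^8(1-\tau)-k\tau(1-\tau^7)\ge\tau(1-\tau)(\tau^7-7k)\ge0 .$$

### The leaves

The hypersurface $\{|x''|=\sigma(s)\}$, where $s=|x'|$, is $G$-minimal exactly when $(s\sigma f'(\sigma'))'=sf(\sigma')$. Put $y=s/\sigma$, $\tau=\sigma'$ and $\omega=m(\tau)$. With a dot denoting $s\,d/ds$, the equation becomes

$$\dot y=y(1-y\tau),\qquad \dot\omega=(1+\tau\omega)(y-\omega),\qquad \tau=m^{-1}(\omega).$$

The origin is a saddle. Its unstable curve is the graph of a smooth odd function $\omega=y/2+O(y^3)$. Along it we may take

$$s=y\exp\int_0^y\frac{\tau}{1-y\tau}\,dy .$$

So $\sigma=s/y$ is smooth, even and positive near $s=0$, and the hypersurface is smooth at the axis.

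This orbit starts in the region $\mathcal D=\{0<y<1,\ y^4<\omega<y\}$. We show that it stays there. On the upper boundary $\omega=y$, we have $\dot y-\dot\omega>0$. On the lower boundary $\omega=y^4$,

$$y^3\,\big(\log(\omega/y^4)\big)^{\displaystyle\cdot}=1-5y^3+\tau y^4(5-y^3).$$

This is positive if $y^3\le1/5$. Otherwise $\omega>5^{-4/3}>1/9$, so (7.2) gives $\tau\ge y^{1/2}$. With $v=y^{3/2}$, the expression is then at least

$$1-5v^2+5v^3-v^5=(1-v)^3(1+3v+v^2)>0 .$$

So the orbit stays in $\mathcal D$. Since $\dot y\ge y(1-y)$, it converges to $(1,1)$.

At $(1,1)$ the eigenvalues are $-(1+\mu)$ and $-(2-\mu)$. The corresponding eigendirections have slopes $2/(1-\mu)$ and $2/\mu>4$. In $\mathcal D$ we have $1-\omega<4(1-y)$, so the orbit is not on the strong stable curve. Hence, for some $c,\delta_0>0$,

$$1-y=cs^{-1-\mu}+O(s^{-1-\mu-\delta_0}),\qquad \sigma=s+cs^{-\mu}+O(s^{-\mu-\delta_0}).$$

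The system gives the corresponding bounds for all derivatives of the remainders. Finally, $\sigma-s\sigma'=\sigma(1-y\tau)>0$.

Let $\Gamma_+$ be this hypersurface, and let $\Gamma_-$ be its image under $x'\leftrightarrow x''$. Then (A1) and (A3) hold, with $\psi$ a multiple of $r^{-\mu}$. So $G$ is admissible.

### Nearby norms

Let $G_j\to G$ be any sequence of norms. It suffices to show that $G_j$ is admissible for large $j$.

*The cone.* Normal graphs of one-homogeneous functions over $\mathcal C$ are cones. By (7.1), the linearization of the minimality equation on such functions is a multiple of $\Delta_{\mathbb T}+1+m_1$. This operator is invertible, because $m_1\notin\mathbb Z$. The implicit function theorem and elliptic regularity give $G_j$-minimal cones $\mathcal C_j$ whose links converge smoothly to that of $\mathcal C$. We identify $\mathcal C_j$ with $\mathcal C$ by the graph map.

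*Condition (A2).* Consider the equation $r^{2-\beta}J_{\mathcal C_j}(r^\beta(1+\phi))=0$, where the unknowns are $\beta\in\mathbb R$ and a mean-zero function $\phi$ on the torus. For the norm $G$, at $\phi=0$ and $\beta\in\{-\mu,\mu-1\}$, its linearization is a multiple of

$$(\dot\beta,\dot\phi)\mapsto m_1(2\beta+1)\dot\beta+2\Delta_{\mathbb T}\dot\phi .$$

This map is invertible. We obtain positive homogeneous Jacobi fields $\psi_j\to\psi$ and $\psi_j^*\to\psi^*$, with exponents $\mu_j\to\mu$ and $\mu_j^*\to\mu^*$.

*Condition (A3).* Write the end of $\Gamma_+$ as the graph of $-\psi+\mathcal R$, and fix $\mu<\gamma<\min\{\mu^*,\mu+\delta_0\}$. Let $\tilde\Gamma_j$ equal $\Gamma_+$ in a large fixed ball, and equal the graph of $-\psi_j+\mathcal R$ over $\mathcal C_j$ outside a larger one. Interpolate with a cutoff in between.

Then $\tilde\Gamma_j\to\Gamma_+$ uniformly in the scale-invariant $C^k$ norms. The $G_j$-mean curvature of $\tilde\Gamma_j$ tends to zero locally smoothly. Since $J_{\mathcal C_j}\psi_j=0$, it is also $O_*(r^{-2-\mu-\delta_0}+r^{-3})$, uniformly in $j$. So it tends to zero in the scale-invariant $C^{0,\alpha}$ norm with weight $r^{-2-\gamma}$.

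For large $j$, the function $Z_\gamma$ of the norm $G$ is still a uniform strict supersolution on $\tilde\Gamma_j$. The same is true of $Z_{\gamma'}$ for a fixed $\gamma'\in(\mu,\gamma)$. By (L), the first gives existence and the second gives uniqueness. So $J$ has a uniformly bounded inverse from $C^{0,\alpha}$ with weight $r^{-2-\gamma}$ to $C^{2,\alpha}$ with weight $r^{-\gamma}$.

The Hölder version of (2.1) and the contraction principle now give a $G_j$-minimal normal graph $\Gamma_{+,j}$ over $\tilde\Gamma_j$, of size $o(1)r^{-\gamma}$. By elliptic regularity, its end is the graph over $\mathcal C_j$ of $h_j=-\psi_j+O_*(r^{-\gamma})$, uniformly in $j$. Since $\mu_j<\gamma$ for large $j$, this is (A3).

*Condition (A1).* Outside a fixed ball, $h_j<0$ and

$$h_j-r\partial_rh_j=-(1+\mu_j)\psi_j+O(r^{-\gamma})<0 .$$

So there $\Gamma_{+,j}$ lies in $\Omega_{+,j}$ and is transverse to rays. Inside the ball, both properties follow from convergence to $\Gamma_+$. Radial projection onto $\Omega_{+,j}\cap\mathbb S^3$ is therefore a proper local diffeomorphism. It has one sheet near the boundary, because $h_j/r$ is monotone along rays. Hence it is a diffeomorphism.

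The same argument applies to $\Gamma_-$. ∎

## References

- [BDG] E. Bombieri, E. De Giorgi, E. Giusti, *Minimal cones and the Bernstein problem*, Invent. Math. 7 (1969).
- [BHM] H. Berestycki, F. Hamel, R. Monneau, *One-dimensional symmetry of bounded entire solutions of some elliptic equations*, Duke Math. J. 103 (2000).
- [Bo] G. Bouchitté, *Singular perturbations of variational problems arising from a two-phase transition model*, Appl. Math. Optim. 21 (1990).
- [CC] L. Caffarelli, A. Córdoba, *Uniform convergence of a singular perturbation problem*, Comm. Pure Appl. Math. 48 (1995).
- [CLL] L. Chen, J. Lan, H. Liu, *The anisotropic De Giorgi conjecture in ℝ⁴*, arXiv:2611.13745.
- [dPKW] M. del Pino, M. Kowalczyk, J. Wei, *On De Giorgi's conjecture in dimension N ≥ 9*, Ann. of Math. 174 (2011).
- [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.
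- [LWWW] H. Lu, S. Wang, J. Wei, Y. Wu, *Entire monotone solutions of the anisotropic Allen–Cahn equation in dimension 5*, arXiv:2608.30904.
- [Mo] F. Morgan, *The cone over the Clifford torus in ℝ⁴ is Φ-minimizing*, Math. Ann. 289 (1991).
- [MY] C. Mooney, Y. Yang, *The anisotropic Bernstein problem*, Invent. Math. 235 (2024); arXiv:2209.15551.
- [Sa] O. Savin, *Regularity of flat level sets in phase transitions*, Ann. of Math. 169 (2009).
- [Si] L. Simon, *Entire solutions of the minimal surface equation*, J. Differential Geom. 30 (1989).
- [SSA] R. Schoen, L. Simon, F. Almgren, *Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals*, Acta Math. 139 (1977).
- [Sz] G. Székelyhidi, *Minimal hypersurfaces with cylindrical tangent cones*, arXiv:2107.14786.
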